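\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbf R}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\RR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Fourier integral operators of rank $k$]{The weak-type $(1,1)$ of Fourier integral operators of rank $k$ and order $-k/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be a Fourier integral operator on $\R^n$ whose phase has a frequency Hessian of rank at most $k$. We show that $T$ is of weak-type $(1,1)$ if its order is $-k/2$. This is sharp, and the case $k=n-1$ is a theorem of Tao. We also show that the $H^1$ and $L^p$ estimates of Seeger, Sogge and Stein hold without their factorization condition. Both results extend to symbols of type $(\rho,1-\rho)$ for $1/2\le\rho\le1$. The main tools are a disintegration of Lebesgue measure along the level sets of the gradient of the phase, and an induction on scales for polynomial phases.
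\end{abstract}

\maketitle

\section{Introduction}

Fix $n\ge2$ and $1/2\le\rho\le1$. By a Fourier integral operator of order $m$ and type $\rho$ we mean an operator
\begin{equation}\label{T-def}
Tf(x)=\int_{\R^n}e^{i\Phi(x,\xi)}a(x,\xi)\hat f(\xi)\,d\xi,\qquad \hat f(\xi)=\int e^{-iy\cdot\xi}f(y)\,dy,
\end{equation}
whose symbol lies in the class $S^m_\rho$ defined by
$$|\partial_x^\alpha\partial_\xi^\beta a(x,\xi)|\le C_{\alpha,\beta}(1+|\xi|)^{m-\rho|\beta|+(1-\rho)|\alpha|}.$$
We assume that $a$ has compact support in $x$ and vanishes\footnote{A symbol supported in $|\xi|\le2$ gives a bounded kernel with compact support in $x$. This is harmless on $L^1$, and locally on $L^p$.} for $|\xi|\le1$. The phase $\Phi$ is real and homogeneous of degree $1$ in $\xi$. On an open conic neighbourhood of the conic closure of $\supp a$, it is smooth and satisfies $\det\nabla_x\nabla_\xi\Phi\ne0$. We say that $T$ has \emph{rank at most $k$} if the matrix $\nabla_\xi^2\Phi$ has rank at most $k$ on this neighbourhood. By homogeneity, the rank is always at most $n-1$.

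Consider first $\rho=1$. Seeger, Sogge and Stein \cite{sss} proved that operators of order $-(n-1)/2$ map $H^1$ to $L^1$, and Tao \cite{tao} proved that they are of weak-type $(1,1)$. Tao's theorem was extended to complex phases, at the same order, in \cite{cr2}. For operators of rank $k$ one expects the critical order to be $-k/2$. Nothing better is possible for an elliptic operator when the rank $k$ is attained: see Ruzhansky \cite{r1} for $L^p$ bounds, and Cardona and Ruzhansky \cite{cr1} for the weak-type bound.

In the positive direction, the expected $H^1$ and $L^p$ bounds were obtained in \cite{sss}, for all $1/2\le\rho\le1$, under an additional \emph{smooth factorization condition}. Roughly speaking, this asks that the kernels of $\nabla^2_\xi\Phi$ extend smoothly across the set where the rank drops. Ruzhansky verified the condition for analytic translation-invariant phases when $n\le4$ or $k\le2$. He also showed that it can fail, for instance for the rank $3$ phase
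$$x\cdot\xi+\xi_1\xi_2^2\xi_5^{-2}+(\xi_3\xi_5-\xi_2\xi_4)^2\xi_5^{-3}$$
on $\R^5$, and he obtained the expected bounds for certain singular examples; see \cite{r2,r3}. A conjecture on the structure of the singularities was proposed in \cite{r4} as a route to the sharp $L^p$ bounds.

We show that the rank hypothesis alone suffices, and that it also gives the weak-type endpoint. Throughout, we put
$$m_0:=-\tfrac12\bigl(k+(n-k)(1-\rho)\bigr).$$

\begin{theorem}\label{main}
Let $1\le k\le n-1$ and $1/2\le\rho\le1$. A Fourier integral operator of rank at most $k$, type $\rho$ and order $m_0$ is of weak-type $(1,1)$.
\end{theorem}

\begin{theorem}\label{hardy}
Under the same hypotheses, the operator maps $H^1$ to $L^1$. An operator of rank at most $k$, type $\rho$ and order $m$ is bounded on $L^p$, $1<p<\infty$, whenever
$$m\le-\bigl(k+(n-k)(1-\rho)\bigr)\Bigl|\frac1p-\frac12\Bigr|.$$
\end{theorem}

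The omitted case $k=0$ is the classical one of pseudo-differential operators. Combining Theorem \ref{main} with \cite{cr1}, we see that an elliptic operator of type $1$ and maximal rank $k$ is of weak-type $(1,1)$ if and only if its order is at most $-k/2$. We do not know of an earlier proof of Theorem \ref{main} for $k<n-1$, even under the factorization condition.

The last section of \cite{tao} asks for symbol classes adapted to the phase, which would unify the results for different ranks. Our method gives such a class for an arbitrary phase, with a loss of $\eps$ derivatives.

\begin{theorem}\label{adapted}
Let $T$ be of order $0$ and type $1$. Suppose that for some $\eps>0$
$$|a(x,\xi)|\le C|\xi|^{-\eps}\det\bigl(I+|\xi|^4(\nabla^2_\xi\Phi(x,\xi))^2\bigr)^{-1/4}.$$
Then $T$ is bounded on $L^1$ and on $L^\infty$.
\end{theorem}

The phase $x\cdot\xi+|\xi|$ shows that one cannot take $\eps=0$ here.

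Before starting the proofs we describe them informally, for the multiplier $e^{i\phi(\xi)}|\xi|^{-k/2}$. Let $J$ be the product of the $k$ largest eigenvalues, in absolute value, of $\nabla^2\phi$ on the unit sphere. Where $J\neq0$, the image of $\nabla\phi$ is a $k$-dimensional manifold, and the level sets of $\nabla\phi$ are affine spaces, which we call \emph{leaves}. Convolution with a measure on this manifold, damped by $|J|^{1/2}$, is an $L^1$-bounded operator $A$ with the right phase and order. One then hopes to write $T=SA$, with $S$ a Calder\'on--Zygmund operator. This factorization is Tao's strategy for $k=n-1$; he credits the idea to Stein. As in \cite{tao}, we use it at frequency $\lambda$ only where $|J|\gtrsim\lambda^{-\delta}$.

The main difficulty is the remaining, degenerate, region. There we need an $L^1$ bound slightly better than $\lambda^{k/2}$ for the inverse Fourier transform of $e^{i\lambda\phi}$. The second dyadic decomposition gives only $\lambda^{(n-1)/2}$. One would like to decompose into slabs of thickness $\lambda^{-1/2}$ around the leaves, but without the factorization condition nearby leaves may point in very different directions.

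We use two observations. First, Lebesgue measure disintegrates along the leaves with \emph{polynomial} densities. Mollifying this disintegration gives an exact partition of unity into slabs, with no need to compare different leaves. This handles the region where $J$ vanishes to finite order. Second, where $J$ is very flat we can replace $\phi$ by a Taylor polynomial. For polynomial phases, the same partition of unity drives an induction on scales, which gives a bound in terms of the minors of the Hessian. That bound loses $\lambda^\eps$, which the flatness of $J$ absorbs.

\section{Notation and preliminary reductions}\label{notation-sec}

We write $X\lesssim Y$ or $X=O(Y)$ for $|X|\le CY$. The constant may depend on $n$, $\rho$, the small exponents chosen below, and finitely many derivative bounds for the phase and the symbol. It never depends on the frequency $\lambda$ or on points such as $y,\eta,\omega$.

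Let $B_t$ be the ball of radius $t$ about the origin. We fix three smooth cutoffs:
\begin{itemize}
\item a radial function $\chi$, supported in $B_2$ and equal to $1$ on $B_1$;
\item a radial function $w\ge0$ of integral $1$, supported in $B_{1/2}$; we put $w_K:=K^nw(K\cdot)$;
\item a function $\zeta:\R\to[0,1]$ with $\zeta(t)=0$ for $|t|\le1$ and $\zeta(t)=1$ for $|t|\ge2$.
\end{itemize}
For $\lambda\ge1$ we put
$$s:=\lambda^{\rho-1},\qquad \Lambda:=\lambda^{-m_0}=\lambda^{k/2}s^{-(n-k)/2}=\lambda^{k\rho/2}s^{-n/2}.$$

The Wiener norm is $\|g\|_\A:=\|\check g\|_1$. It is submultiplicative. It is unchanged by affine changes of variable, and by multiplication by $e^{i\ell}$ with $\ell$ real and affine. Suppose that in some orthonormal coordinates $|\partial^\alpha g|\le\prod t_i^{\alpha_i}$ for $|\alpha|\le n+1$, where $1\le t_i\le t$. Then Cauchy--Schwarz and Plancherel give
\begin{equation}\label{bern}
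\int(1+|x|/t)\,|\check g(x)|\,dx\lesssim|\supp g|^{1/2}\prod_i t_i^{1/2}.
\end{equation}

We need two standard facts about Fourier integral operators. The first is that operators of order $0$ and type $\rho$ are bounded on $L^2$, with a bound depending on finitely many symbol estimates \cite{h1,ds}.

The second is a change of phase. Near any point of the canonical relation, one can choose the coordinates $x$ so that $y$ and the covariable of $x$ are coordinates on the relation \cite[\S25.3]{h2}. Localize $T$ near that point. The Fourier transform of its kernel in $x$ is then an oscillatory integral with one non-degenerate critical point. By stationary phase, modulo a Schwartz kernel, the localized operator takes the form
\begin{equation}\label{normal}
\widehat{Tf}(\xi)=\int e^{-i\Phi(y,\xi)}a(y,\xi)f(y)\,dy
\end{equation}
with a new non-degenerate phase $\Phi$ and a new symbol $a\in S^m_\rho$, compactly supported in $y$. (For $\rho=1/2$ there is no asymptotic expansion, but the symbol bounds persist.) In either form, the projection of the canonical relation to the $(x,y)$ variables has rank $n+\operatorname{rank}\nabla^2_\xi\Phi$. So the rank hypothesis is preserved. The adjoint of \eqref{T-def} already has the form \eqref{normal}. Thus it suffices to study \eqref{normal}, and to estimate $Tf$ on a fixed compact set.

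Take a dyadic partition of unity $\sum_j\psi(2^{-j}\xi)$, with $\psi$ supported where $|\xi|$ is comparable to a large constant. Cut $\psi$ into finitely many pieces supported in unit balls, localize in $y$, and discard bounded frequencies. We may then assume that
$$T=\sum_{j\ge0}T_j,\qquad T_j\text{ has symbol }a(y,\xi)b_0(2^{-j}\xi).$$
Here $b_0$ is supported in $\omega_0+B_1$ for some $|\omega_0|\ge20n$. The symbol $a$ and the function $f$ are supported, in $y$, in a small ball $Y$. The hypotheses on $\Phi$ hold near the closure of $Y\times(\omega_0+B_{10n})$.

Sections \ref{leaf-sec}--\ref{deg-sec} concern the single function $\phi=-\Phi(y,\cdot)$ and do not use homogeneity. In those sections we translate $\omega_0$ to the origin.

\section{The leaves of the phase}\label{leaf-sec}

Let $\phi$ be a smooth real function on an open set $\Omega\subset\R^n$, whose Hessian $H:=\nabla^2\phi$ has rank at most $k$. For the moment any $0\le k\le n$ is allowed. Let $J$ be the sum of the principal $k\times k$ minors of $H$. Then $U:=\{J\neq0\}$ is the set where the rank equals $k$. On $U$, the function $J$ is the product of the non-zero eigenvalues $\mu_1,\dots,\mu_k$ of $H$. Every $k\times k$ minor of $H$ is $O(|J|)$.

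For $\eta\in U$, let $V_\eta:=\ker H(\eta)$, and let $\Pi_\eta$ be the orthogonal projection onto $V_\eta$. Note that $J\Pi=\prod_i(\mu_i-H)$ is a polynomial in the entries of $H$. We write
$$\Psi(\omega,\eta):=\phi(\eta)+(\omega-\eta)\cdot\nabla\phi(\eta).$$

The first lemma is classical; it goes back to Hartman and Nirenberg \cite{hn}. We include the proof.

\begin{lemma}\label{leaf}
Let $\eta\in U$, and let $D\ni\eta$ be a relatively open convex subset of $(\eta+V_\eta)\cap\Omega$. Then $D\subset U$, and $\nabla\phi$, $\ker H$ and the signature $\sgn H$ are constant on $D$. The inverse of $H|_{V_\eta^\perp}$ is an affine function on $D$. In particular,
$$p_\eta(v):=J(\eta)/J(\eta+v)\qquad(\eta+v\in D)$$
is a positive polynomial of degree at most $k$.
\end{lemma}

\begin{proof}
Put $V=V_\eta$, and use coordinates $(u,v)\in V^\perp\times V$ centred at $\eta$. The block $H_{uu}$ is invertible at $\eta$. So with $\theta=\nabla_u\phi$, the pair $(\theta,v)$ is a local coordinate system. The partial Legendre transform $\phi^*(\theta,v)=u\cdot\theta-\phi$ satisfies
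\begin{gather*}
\nabla_\theta\phi^*=u,\qquad\nabla_v\phi^*=-\nabla_v\phi,\qquad\nabla^2_\theta\phi^*=H_{uu}^{-1},\\
\nabla_v^2\phi^*=H_{vu}H_{uu}^{-1}H_{uv}-H_{vv}=0,
\end{gather*}
the last equality by the rank hypothesis. Hence, for fixed $\theta$, both $u$ and $H_{uu}^{-1}$ are affine in $v$, and $\nabla\phi$ is constant. At $\eta$ we have $\partial u/\partial v=-H_{uu}^{-1}H_{uv}=0$. So the level set of $\theta$ through $\eta$ is locally $\{u=0\}$, and $\ker H=V$ on it.

It follows that the set of points of $D$ with $\ker H=V$ is relatively open. On its component through $\eta$, the gradient $\nabla\phi$ is constant and $H_{uu}^{-1}$ is affine. An affine function is locally bounded, so $H_{uu}$ remains invertible at the limit points of this component in $D$. The component is therefore closed in $D$, and equals $D$.
\end{proof}

Now let $\Omega$ be convex. We call $(\eta+V_\eta)\cap\Omega$ the \emph{leaf} through $\eta$. Let $\kappa(v):=\int_{V_\eta^\perp}w(u+v)\,du$ for $v\in V_\eta$; this is a radial bump function, the same for all $\eta$. Define a positive measure $\nu_\eta$ on the leaf, of mass $|\nu_\eta|$, by
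$$\int f\,d\nu_\eta:=\int_{\R^n}f(\eta+\Pi_\eta v)p_\eta(\Pi_\eta v)w(v)\,dv=\int_{V_\eta}f(\eta+v)p_\eta(v)\kappa(v)\,dv.$$
The next lemma is in the spirit of the needle decompositions of convex geometry \cite{kls}.

\begin{lemma}\label{needle}
For $v\in\R^n$, consider the map $F_v(\eta):=\eta+\Pi_\eta v$, at those $\eta\in U$ which it sends into $\Omega$. It has inverse $F_{-v}$ and Jacobian $p_\eta(\Pi_\eta v)$. Consequently, for bounded measurable $h$, and at distance more than $1$ from $\partial\Omega$, we have the identity of measures
\begin{equation}\label{disint}
\int_Uh(\eta)\,\nu_\eta\,d\eta=1_U(\omega)\,\bar h(\omega)\,d\omega,\qquad \bar h(\omega):=\int_{V_\omega}h(\omega+v)\kappa(v)\,dv.
\end{equation}
\end{lemma}

\begin{proof}
Since $\Pi$ is constant on leaves, $F_{-v}$ inverts $F_v$, and $DF_v(\eta)$ is the identity on $V_\eta$. Differentiating $\nabla\phi\circ F_v=\nabla\phi$ gives $H(F_v\eta)DF_v(\eta)=H(\eta)$. So the map induced by $DF_v(\eta)$ on $\R^n/V_\eta$ has determinant $J(\eta)/J(F_v\eta)$. To get \eqref{disint}, substitute $\omega=F_v(\eta)$ and integrate against $w(v)\,dv$.
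\end{proof}

Given $K\ge2$, we thicken the leaves into slabs by setting
$$\beta_\eta:=\nu_\eta*w_K,\qquad \Theta_\eta(z',z''):=\eta+O_\eta(z'/K,z''),\qquad(z',z'')\in\R^k\times\R^{n-k}.$$
Here $O_\eta$ is any orthogonal map taking $\{0\}\times\R^{n-k}$ to $V_\eta$. Identifying these two spaces, we have
$$\beta_\eta(\Theta_\eta z)=K^k\int(p_\eta\kappa)(z''-v/K)\,w(z',v)\,dv.$$
All norms on polynomials of degree at most $k$ are equivalent. Hence
\begin{equation}\label{slab}
\supp(\beta_\eta\circ\Theta_\eta)\subset B_1,\qquad|\partial^\alpha(\beta_\eta\circ\Theta_\eta)|\le C_{n,\alpha}K^k|\nu_\eta|.
\end{equation}
The function $\phi-\Psi(\cdot,\eta)$ vanishes to second order on the leaf, so on $B_1$ we also have
\begin{equation}\label{slab-phase}
\bigl|\partial^\alpha\bigl[(\phi-\Psi(\cdot,\eta))\circ\Theta_\eta\bigr]\bigr|\lesssim_\alpha K^{-2}.
\end{equation}

For the rest of this section, $\Omega=B_{10n}$, the function $\phi$ is smooth up to the boundary, and $1\le k\le n-1$. Although $J$ may vary wildly across the leaves, it varies very little along them.

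\begin{lemma}\label{slow}
If $\eta\in U$ and $\eta+v$ lies on its leaf, then for every $\eps>0$
$$|J(\eta)|^{\eps}\lesssim_\eps p_\eta(v)\lesssim_\eps|J(\eta)|^{-\eps}.$$
In particular $|J(\eta)|^2\lesssim|J(\eta+v)|\lesssim|J(\eta)|^{1/2}$.
\end{lemma}

\begin{proof}
Let $e\in V_\eta$ be a unit vector. Write $q(t):=p_\eta(te)=\prod_i(1-t/t_i)$, with at most $k$ complex roots $t_i$. If no root has modulus less than $1$, then $q$ is bounded on bounded sets. Otherwise let $\varrho=\min|t_i|<1$.

The coefficients of $q$ satisfy $|q_i|\lesssim\varrho^{-i}$. The Taylor coefficients $c_l$ of $1/q(t)=J(\eta+te)/J(\eta)$ satisfy $|c_l|\lesssim_l|J(\eta)|^{-1}$. For any $N$, comparing coefficients gives the polynomial identity
$$1-q(t)\sum_{l<N}c_lt^l=\sum_{l\ge N,\ i+l<N+k}q_ic_lt^{i+l}.$$
Evaluating at a root of modulus $\varrho$ gives $1\lesssim_N\varrho^N|J(\eta)|^{-1}$. Hence $|q(t)|\lesssim\varrho^{-k}\lesssim_N|J(\eta)|^{-k/N}$ for bounded $t$, which is the upper bound.

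Applying the upper bound at $\eta+v$ gives $p_\eta(v)^{-1}\lesssim(|J(\eta)|/p_\eta(v))^{-\eps}$. This implies the lower bound.
\end{proof}

\begin{lemma}\label{cover}
For $0<t\lesssim1$, the set $\nabla\phi(\overline{B_2})$ can be covered by $O(t^{-k})$ balls of radius $t$ centred on it.
\end{lemma}

\begin{proof}
Call $\eta$ \emph{good} if $\nabla\phi$ is identically equal to $\nabla\phi(\eta)$ on some $(n-k)$-dimensional disc of radius $1$ in $\overline{B_{n+3}}$. By compactness, the set of good points is closed. Let $Z_d$ be the closure of the set where $H$ has rank at least $d$, so that $Z_{k+1}$ is empty. We show that every $\eta\in Z_d\cap B_{3+d}$ is good, by downward induction on $d\le k$.

By closedness and the inductive hypothesis, we may assume that the rank at $\eta$ is $d$ and that $\eta\notin Z_{d+1}$. Let $D$ be the largest open disc in $\eta+\ker H(\eta)$ that is centred at $\eta$, has radius at most $1$, and avoids $Z_{d+1}$. By Lemma \ref{leaf} on $\Omega\setminus Z_{d+1}$, the gradient is constant on $\overline D$. Either $D$ has radius $1$, or $\overline D$ contains a point of $Z_{d+1}\cap B_{4+d}$, which is good. In both cases $\eta$ is good.

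Thus every point of $\overline{B_2}$ is good. Take a $t$-separated set of values of $\nabla\phi$ on $\overline{B_2}$. Since $\nabla\phi$ is Lipschitz, the $ct$-neighbourhoods of the corresponding discs are disjoint for small $c$. Each has measure $\gtrsim t^k$, so there are $O(t^{-k})$ of them.
\end{proof}

\section{Splitting into degenerate and non-degenerate components}\label{split-sec}

Let $\phi$ be as in the last two lemmas, and let $\rho>1/2$. Let $b$ be a function with
\begin{equation}\label{b-est}
\supp b\subset B_1,\qquad|\partial^\alpha b|\lesssim_\alpha s^{-|\alpha|}.
\end{equation}
Let $\delta>0$ be small, depending on $n$ and $\rho$, and put $\tau:=\lambda^{-\delta}$. We approximate $e^{i\lambda\phi}b$ by a superposition of plane waves,
$$\RR b(\omega):=\lambda^{k/2}\int_Ue^{i\lambda\Psi(\omega,\eta)}c_b(\omega,\eta)\,\zeta(J(\eta)/\tau)\,d\eta.$$
With $v:=\Pi_\eta(\omega-\eta)$, the amplitude is
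$$c_b(\omega,\eta):=(2\pi)^{-k/2}e^{i\pi\sgn H(\eta)/4}\,|J(\eta)|^{1/2}\,p_\eta(v)^{1/2}\kappa(v)\,b(\eta+v)\,\chi(\omega).$$
It is supported where $\omega,\eta\in B_2$. The factor $|J|^{1/2}$ is the damping used in \cite{tao}. The factor $p_\eta^{1/2}$ corrects for the variation of $J$ along the leaves.

By Lemma \ref{slow}, each derivative of the polynomial $p_\eta$ is $O_\eps(|J(\eta)|^{-\eps})$ on the support of $\kappa$, and $p_\eta\gtrsim_\eps|J(\eta)|^\eps$ there. So if we write $\omega=\omega'+\omega''$ with $\omega'\perp V_\eta$ and $\omega''\in V_\eta$, then
\begin{equation}\label{c-est}
|\partial_{\omega'}^\alpha\partial_{\omega''}^\beta c_b(\omega,\eta)|\lesssim_{\alpha,\beta}|J(\eta)|^{1/4}s^{-|\beta|}.
\end{equation}
Taking the inverse Fourier transform in $\omega$, we get from \eqref{bern} that
\begin{equation}\label{c-kernel}
\lambda^{k/2}\int(1+s|x|)\,|\check c_b(x,\eta)|\,dx\lesssim|J(\eta)|^{1/4}\Lambda.
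\end{equation}

Theorems \ref{main} and \ref{hardy} rest on the following approximation.

\begin{proposition}\label{key}
There are $\delta,\delta'>0$, depending only on $n$ and $\rho$, such that
$$\|e^{i\lambda\phi}b-\RR b\|_\A\lesssim\lambda^{-\delta'}\Lambda.$$
\end{proposition}

In the proof we may take $\lambda$ large. Call a function \emph{tame} if its derivatives of each order $l$ are $O(\tau^{-C_l})$, with $C_l$ independent of $\delta$. We shall use tameness only for a number of derivatives depending on $n$ and $\rho$. So every factor $\tau^{-C}$ below can be made smaller than any prescribed positive power of $\lambda$, by the choice of $\delta$.

On $B_3$, define $\gamma$ to be the leafwise average $\bar h$ of $h=\zeta(J/\tau)$ on $U$, and to be zero off $U$. By Lemma \ref{slow}, $\gamma$ is supported where $|J|\gtrsim\tau^2$. Since $\gamma(\omega)=\int h(\omega+\Pi_\omega v)w(v)\,dv$ and $J\Pi$ is smooth, $\gamma$ is smooth and tame. We call $e^{i\lambda\phi}b\gamma$ the non-degenerate component, and $e^{i\lambda\phi}b(1-\gamma)$ the degenerate one.

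Section \ref{poly-sec} proves a Wiener norm estimate with an $\eps$ loss. Section \ref{nondeg-sec} shows that $\RR b$ is close to the non-degenerate component. Section \ref{deg-sec} deals with the degenerate component and completes the proof of the proposition.

\section{Wiener norms for an arbitrary phase}\label{poly-sec}

For a smooth real function $P$, let $\W_P(\omega)$ be the largest absolute value of a square minor of $\nabla^2P(\omega)$, including the empty minor $1$. Thus $\W_P\sim\det(I+(\nabla^2P)^2)^{1/2}$. The next result needs no rank hypothesis.

\begin{proposition}\label{wiener}
Let $\phi$ be real and smooth on $\overline{B_{10n}}$. Let $\delta_1,\eps>0$, and let $B\subset B_3$ be a ball of radius $r=\lambda^{-\delta_1}$. If $g$ is supported in $B$ and $|\partial^\alpha g|\le(rs)^{-|\alpha|}$ for $|\alpha|\le n+1$, then
$$\|e^{i\lambda\phi}g\|_\A\lesssim_{\delta_1,\eps}\lambda^\eps s^{-n/2}\sup_B\W_{\lambda\phi}^{\rho/2}.$$
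\end{proposition}

Suppose that $\nabla^2\phi$ has rank at most $k$, so that $\W_{\lambda\phi}\lesssim\lambda^k$. Taking $\delta_1$ small and summing over $O(r^{-n})$ balls, we obtain
\begin{equation}\label{crude}
\|e^{i\lambda\phi}g\|_\A\lesssim_\eps\lambda^\eps\Lambda\max_{|\alpha|\le n+1}s^{|\alpha|}\|\partial^\alpha g\|_\infty\qquad(\supp g\subset B_2).
\end{equation}

We prove the proposition by induction on scales within the class of polynomials of bounded degree, a device familiar from decoupling theory (see for instance \cite{ly}). The idea is that a polynomial with a large Hessian is close, after normalization, to a polynomial $P_0$ of some rank $d\ge1$. Cutting into slabs around the leaves of $P_0$ costs a factor $K^d$. On each slab, the minors decrease by a factor $K^{2d}$.

For a real polynomial $P$ of degree at most $D$, put
$$W(P):=\sup_{B_1}\W_P,\qquad\sigma(P):=1+\sup_{B_1}\|\nabla^2P\|.$$

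\begin{lemma}\label{step}
There is a constant $C_0=C_0(n,D)\ge1$ such that for each $K\ge2$ there is a $\sigma_0$ with the following property. If $\sigma(P)\ge\sigma_0$, then there is a real polynomial $P_0$, whose Hessian has maximal rank $d\ge1$, such that
$$\sigma(P\circ\Theta_\eta)\le C_0K^{-2}\sigma(P),\qquad W(P\circ\Theta_\eta)\le C_0K^{-2d}W(P)$$
for all $\eta\in U\cap B_3$. Here $U$ and $\Theta_\eta$ are formed from $P_0$, with $d$ in place of $k$.
\end{lemma}

\begin{proof}
Fix $K$, and let $P_i$ be any sequence with $\sigma_i:=\sigma(P_i)\to\infty$. It suffices to find a $P_0$ that works for infinitely many $i$, with $C_0$ depending only on $n$ and $D$. Remove the affine parts of the $P_i$, and put $W_i:=W(P_i)$. After passing to a subsequence, $P_i/\sigma_i$ converges to a polynomial $P_0$ with $\sup_{B_1}\|\nabla^2P_0\|=1$. We may also assume that each minor of $\nabla^2P_i$, divided by $W_i$, converges to a polynomial bounded by $1$ on $B_1$.

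The maps $\Theta_\eta$ range over a bounded set, so the rescaled Hessians and minors converge uniformly in $\eta$. We therefore only have to prove the two bounds for the limits. The first follows from \eqref{slab-phase} applied to $P_0$.

For the second, fix $\eta$, and use the coordinates $(u,v)\in\R^d\times\R^{n-d}$ given by $O_\eta$ and centred at $\eta$. Let $M_{I,I'}$ be the limiting normalized minor with rows $I$ and columns $I'$ in these coordinates. It is a polynomial whose degree and coefficients are bounded in terms of $n$ and $D$. Let $\ell(I)$ be the number of elements of $\{1,\dots,d\}$ missing from $I$. After composition with $\Theta_\eta$, this minor becomes
$$K^{-2d+\ell(I)+\ell(I')}M_{I,I'}(u/K,v).$$
So it suffices to show that every monomial of $M_{I,I'}$ has degree at least $\ell(I)+\ell(I')$ in $u$. This is a qualitative statement. It follows if
\begin{equation}\label{vanish}
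|M_{I,I'}(u,v)|\le C_\eta|u|^{\ell(I)+\ell(I')}
\end{equation}
near the origin, where now the constant may depend on $\eta$ and $P_0$.

Let $H^i=\nabla^2P_i$. Near the origin, and for large $i$, we have $|\det H^i_{uu}|\sim\sigma_i^d$. Write
$$H^i=L_i^T\Delta_iL_i,\qquad L_i=\begin{pmatrix}I&(H^i_{uu})^{-1}H^i_{uv}\\0&I\end{pmatrix},\qquad\Delta_i=\begin{pmatrix}H^i_{uu}&0\\0&S_i\end{pmatrix},$$
where $S_i$ is the Schur complement. The matrices $L_i$ converge to the corresponding matrix $L$ for $P_0$. By Lemma \ref{leaf}, the off-diagonal block of $L$ vanishes when $u=0$, so it is $O(|u|)$.

Since $L_i^{-1}$ is bounded, all minors of $\Delta_i$ are $O(W_i)$. In particular, all minors of $S_i$, including the empty one, are $O(\sigma_i^{-d}W_i)$. Hence a minor of $\Delta_i$ is $O(W_i/\sigma_i)$ unless both its rows and its columns include $\{1,\dots,d\}$. The Cauchy--Binet formula now gives, in the limit,
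$$|M_{I,I'}|\lesssim\sum_{N,N'\supset\{1,\dots,d\}}|\det L_{N,I}|\,|\det L_{N',I'}|.$$
In the submatrix $L_{N,I}$, each of the $\ell(I)$ rows indexed by $\{1,\dots,d\}\setminus I$ is $O(|u|)$. This proves \eqref{vanish}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{wiener}]
Choose $D$ with $\lambda^nr^{D-n}\le1$, and replace $\phi$ by its Taylor polynomial $\phi_D$ of degree $D$ at the centre of $B$. On $B$, this changes the minors of $\lambda\nabla^2\phi$ by $O(1)$. The factor $e^{i\lambda(\phi-\phi_D)}$ has bounded derivatives up to order $n+1$, so it can be absorbed into $g$. Now rescale $B$ to $B_1$. We are left to bound
$$\mathcal N(P,g):=\|e^{iP}\chi g\|_\A,$$
where $P$ has degree at most $D$, and
$$\sigma(P)\lesssim\lambda,\qquad W(P)\lesssim\sup_B\W_{\lambda\phi},\qquad|\partial^\alpha g|\lesssim s^{-|\alpha|}\quad(|\alpha|\le n+1).$$

Let $K$ be a large constant. Suppose that $\sigma(P)\ge\sigma_0$, and take $P_0$ from Lemma \ref{step}. The set $U$ has full measure, since its complement is the zero set of a non-zero polynomial. So \eqref{disint} gives
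$$\chi=\int_{U\cap B_3}\chi\beta_\eta\,d\eta,\qquad\int_{U\cap B_3}|\nu_\eta|\,d\eta\le|B_4|.$$
Change variables by $\Theta_\eta$ in each term, and use \eqref{slab} and the algebra property. This gives
$$\mathcal N(P,g)\le C_1K^d\sup_\eta\mathcal N(P\circ\Theta_\eta,g\circ\Theta_\eta),$$
with $C_1=C_1(n)\ge1$. Note that $K^d=|\det\Theta_\eta|^{-1}$, where the determinant is that of the linear part.

We iterate this inequality until $\sigma<\sigma_0$. Consider a chain of $M$ steps, with composite affine map $\Theta$. Since $\sigma\ge1$ and $W\ge1$ always, Lemma \ref{step} gives
$$K^{2M}\le C_0^M\sigma(P),\qquad|\det\Theta|^{-2}\le C_0^MW(P).$$
If $K$ is large enough, the first bound shows that the iteration terminates and that $(C_0C_1)^M\lesssim\lambda^\eps$. It also shows that the singular values $a_i$ of $\Theta$ satisfy $\lambda^{-1/2-\eps}\lesssim a_i\le1$.

At the end of the chain the phase has a bounded Hessian. So by \eqref{bern},
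$$\mathcal N(P\circ\Theta,g\circ\Theta)\lesssim\prod_i\max(1,a_i/s)^{1/2}.$$
Since $0\le2(1-\rho)\le1$, we have $\max(1,a_i/s)\lesssim\lambda^\eps s^{-1}a_i^{2(1-\rho)}$. The chain therefore contributes at most
$$\lambda^{C\eps}s^{-n/2}|\det\Theta|^{-\rho}\lesssim\lambda^{C'\eps}s^{-n/2}W(P)^{\rho/2}.$$
Here $C$ and $C'$ depend only on $n$, and $\eps$ is arbitrary.
\end{proof}

\section{The non-degenerate component}\label{nondeg-sec}

We return to the setting of Section \ref{split-sec}. The critical set of $\eta\mapsto\Psi(\omega,\eta)$ is the leaf through $\omega$. We apply stationary phase across this leaf, and then integrate along it.

\begin{lemma}\label{stat}
There is a $c_0=c_0(\rho)>0$ such that the following holds for small $\delta$. If $b$ is supported in $B_1$ and $|\partial^\alpha b|\lesssim_\alpha(\tau s)^{-|\alpha|}$, then
$$|\partial^\alpha(e^{-i\lambda\phi}\RR b-b\gamma)|\lesssim\lambda^{-c_0}s^{-|\alpha|}\qquad(|\alpha|\le n+1).$$
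\end{lemma}

\begin{proof}
Fix $\vartheta$ with $\max(1/3,1-\rho)<\vartheta<1/2$, and put $h:=\lambda^{-\vartheta}\le s$. On the support of the integrand defining $\RR b$ we have $|J(\eta)|\ge\tau$, so all factors of the amplitude other than $b$ are tame. Let $\omega_1:=\eta+\Pi_\eta(\omega-\eta)$. This point lies on the leaf through $\eta$, so $|J(\omega_1)|\gtrsim\tau^2$. Also
\begin{equation}\label{grad}
|\nabla_\eta\Psi|=|H(\eta)(\omega-\eta)|\gtrsim\tau|\omega-\omega_1|.
\end{equation}

Suppose first that $|J(\omega)|\le\tau^3$. Then $\gamma$ vanishes near $\omega$, and $|\omega-\omega_1|\gtrsim\tau^2$. Each integration by parts in $\eta$ gains $(\lambda s)^{-1}\tau^{-C}$, and each derivative in $\omega$ costs at most $\lambda\tau^{-C}$. The claim follows in this case.

Now suppose that $|J(\omega)|>\tau^3$. Write $\eta=\omega+u+v$ with $u\perp V_\omega$ and $v\in V_\omega$. Since $\Pi_\eta=\Pi_{\omega_1}$ and $J\Pi$ is smooth, we have $\|\Pi_\omega-\Pi_\eta\|\lesssim\tau^{-C}|\omega-\omega_1|$. Hence $|u|\lesssim\tau^{-C}|\omega-\omega_1|$. By \eqref{grad}, on the support of $1-\chi(u/h)$ each integration by parts gains $(\lambda h^2)^{-1}\tau^{-C}$. So we may insert the cutoff $\chi(u/h)$, with an error which is $O(\lambda^{-1})$ together with its first $n+1$ derivatives.

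Use a tame local orthonormal frame, depending on $\omega$, to regard $u$ and $v$ as variables in $\R^k$ and $\R^{n-k}$. At $u=0$ we have $\Psi=\phi(\omega)$ and $\nabla_\eta\Psi=0$. To find the Hessian $Q$ of $\Psi$ in $u$ there, let $G_t$ be the restriction of $H(\omega+tv)$ to $V_\omega^\perp$. Differentiating $\nabla_\eta\Psi=H(\eta)(\omega-\eta)$ gives $Q=-G_1-G_1'$, where the prime denotes the $t$-derivative. By Lemma \ref{leaf}, $G_t^{-1}$ is affine in $t$, so $G_1'=-G_1(G_1^{-1}-G_0^{-1})G_1$. Therefore
$$Q=-G_1G_0^{-1}G_1,\qquad|\det Q|=\frac{J(\omega+v)^2}{|J(\omega)|},\qquad\sgn Q=-\sgn H(\omega+v).$$
By Lemma \ref{slow}, $Q$ and $Q^{-1}$ are tame.

Put $u=hz$ and $\mu=\lambda h^2$. By Taylor's theorem, $\lambda(\Psi-\phi(\omega))-\frac\mu2Qz\cdot z$ is $\lambda h^3\le1$ times a tame function of $(\omega,v,z)$. We absorb this term into the amplitude. What remains of $e^{-i\lambda\phi}\RR b$ is
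$$\int\mu^{k/2}\int e^{i\mu Qz\cdot z/2}g(\omega,v,z)\,dz\,dv.$$
Here $g$ has bounded support in $(v,z)$, and
$$|\partial_\omega^\alpha\partial_z^\beta g|\lesssim\tau^{-C}s^{-|\alpha|},\qquad g(\omega,v,0)=c_b(\omega,\omega+v)\,\zeta(J(\omega+v)/\tau).$$
By Parseval's formula, with $\hat g$ the Fourier transform in $z$, the integrand in $v$ equals
$$(2\pi)^{-k/2}|\det Q|^{-1/2}e^{i\pi\sgn Q/4}\int e^{-iQ^{-1}\theta\cdot\theta/2\mu}\,\hat g(\omega,v,\theta)\,d\theta.$$
Replace the exponential inside the integral by $1$. After $\alpha$ derivatives in $\omega$, the error is $O(\mu^{-1}\tau^{-C}s^{-|\alpha|})$.

For the main term, note that
$$c_b(\omega,\omega+v)=(2\pi)^{-k/2}e^{i\pi\sgn H(\omega+v)/4}\,|J(\omega+v)|\,|J(\omega)|^{-1/2}\kappa(v)b(\omega).$$
So the main term is $b(\omega)\kappa(v)\zeta(J(\omega+v)/\tau)$, whose integral in $v$ is $b(\omega)\gamma(\omega)$. The lemma follows with $c_0=(1-2\vartheta)/2$.
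\end{proof}

\section{The degenerate component}\label{deg-sec}

We now prove Proposition \ref{key}. Put
$$N:=20n,\qquad r:=\tau^{1/(8nN)}.$$
For small $\delta$ we have $r^N\ge\lambda^{-1}$ and $rs\ge\lambda^{-1/2}$. Split $b=\sum_Bb_B$ using a smooth partition of unity subordinate to $O(r^{-n})$ balls $B$ of radius $r$. Then $|\partial^\alpha b_B|\lesssim(rs)^{-|\alpha|}$. Since $\RR$ is linear, it suffices to show that
\begin{equation}\label{ball}
\|e^{i\lambda\phi}b_B-\RR b_B\|_\A\lesssim r^{3n/2}\Lambda
\end{equation}
for each $B$. There are two cases.

\emph{Case 1: $|J|\le r^N$ on $2B$.} Here both terms in \eqref{ball} are small. We have $\W_{\lambda\phi}\lesssim\lambda^kr^N+\lambda^{k-1}\lesssim\lambda^kr^N$ on $B$. So Proposition \ref{wiener} gives
$$\|e^{i\lambda\phi}b_B\|_\A\lesssim_\eps\lambda^\eps r^{N/4}\Lambda,$$
which is acceptable for small $\eps$. If $c_{b_B}(\cdot,\eta)\not\equiv0$, then the leaf through $\eta$ meets $B$. By Lemma \ref{slow}, this forces $|J(\eta)|\lesssim r^{N/2}$. Using \eqref{c-kernel} with $rs$ in place of $s$, we get
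$$\|\RR b_B\|_\A\lesssim r^{N/8-n/2}\Lambda=r^{2n}\Lambda.$$

\emph{Case 2: $|J(\omega_*)|>r^N$ for some $\omega_*\in2B$.} We first record a sublevel set estimate of Remez type:
\begin{equation}\label{sublevel}
|\{\omega\in2B:|J(\omega)|\le t\}|\lesssim t^{1/N}\qquad(t\ge0).
\end{equation}
Indeed, suppose that this set meets a ray from $\omega_*$ in a set of length $\ell>0$. Choose $N+1$ points of the intersection at mutual distances $\gtrsim\ell$. Lagrange interpolation at these points gives $r^N\lesssim t(r/\ell)^N+r^{N+1}$. Since $r$ is small, $\ell\lesssim t^{1/N}$. Integrating in polar coordinates gives \eqref{sublevel}. In particular $2B\setminus U$ is a null set.

Put $K:=\lambda^{1/2}$, and write
$$1=\gamma+(\gamma*w_K-\gamma)+(1-\gamma)*w_K.$$
By Lemma \ref{stat} and \eqref{crude}, we have $\|e^{i\lambda\phi}b_B\gamma-\RR b_B\|_\A\lesssim\lambda^{\eps-c_0}\Lambda$. Since $\gamma$ is tame, $\gamma*w_K-\gamma$ is $\lambda^{-1/2}$ times a tame function. By \eqref{crude}, it contributes $O(\lambda^{\eps-1/2}\tau^{-C}\Lambda)$. Both bounds are acceptable if $\delta$ and $\eps$ are small.

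It remains to treat the third term. Since $2B\setminus U$ is null, \eqref{disint} gives
$$(1-\gamma)*w_K=\int_U\bigl(1-\zeta(J(\eta)/\tau)\bigr)\beta_\eta\,d\eta\qquad\text{on }B.$$
Only those $\eta$ contribute for which $|J(\eta)|\le2\tau$ and $\supp\beta_\eta$ meets $B$. Call the set of these $E$.

For $\eta\in E$, remove the affine phase $\lambda\Psi(\cdot,\eta)$ and change variables by $\Theta_\eta$. By \eqref{slab-phase}, the remaining phase has bounded derivatives. Each derivative of $b_B\circ\Theta_\eta$ costs $(rs)^{-1}$ in the $n-k$ leaf directions, and $(Krs)^{-1}\le1$ in the others. So \eqref{slab} and \eqref{bern} give
\begin{equation}\label{one-slab}
\|e^{i\lambda\phi}b_B\beta_\eta\|_\A\lesssim K^k(rs)^{-(n-k)/2}|\nu_\eta|\le r^{-n/2}\Lambda|\nu_\eta|.
\end{equation}

Finally we bound the total mass. If $\eta\in E$, then $F_v(\eta)\in2B$ for all $v$ in some ball of radius $r/2$ contained in $B_1$. The function $v\mapsto p_\eta(\Pi_\eta v)$ is a polynomial of degree at most $k$, positive on $B_1$. Its supremum on $B_1$ is therefore at most $Cr^{-n-k}$ times its integral over that small ball. Hence
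$$|\nu_\eta|\lesssim r^{-2n}\int_{B_1}1_{2B}(F_v\eta)\,p_\eta(\Pi_\eta v)\,dv.$$
Integrate over $E$ and substitute $\omega=F_v(\eta)$, using Lemma \ref{needle}. By Lemma \ref{slow} we have $|J(\omega)|\lesssim\tau^{1/2}$. So \eqref{sublevel} gives
$$\int_E|\nu_\eta|\,d\eta\lesssim r^{-2n}\tau^{1/(2N)}=r^{2n}.$$
Together with \eqref{one-slab}, this proves \eqref{ball}, and hence Proposition \ref{key}.

\section{Factorization, and the weak-type bound for $\rho=1$}\label{factor-sec}

We now prove Theorem \ref{main} when $\rho=1$. It suffices to bound the partial sums $\sum_{j\le j_1}T_j$ uniformly in $j_1$, since they converge in $L^2$ for $f\in L^2$. We shall use the inequality
\begin{equation}\label{sum}
\Bigl\|\sum_iF_i\Bigr\|_{1,\infty}\le\Bigl(\sum_i\|F_i\|_{1,\infty}^{1/2}\Bigr)^2,
\end{equation}
which follows by dividing the level among the $F_i$ in proportion to $\|F_i\|_{1,\infty}^{1/2}$.

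Expand $a(y,\xi)$ in a Fourier series in $y$. The coefficients are symbols of order $-k/2$ with rapidly decreasing bounds, and the exponentials can be absorbed into $f$. By \eqref{sum}, we may therefore assume that $a=a(\xi)$ for $y\in Y$.

Apply Proposition \ref{key} with $\phi=-\Phi(y,\cdot)$, $b=b_0$ and $\lambda=2^j$. Denote the resulting $J$ and $c_b$ by $J_y$ and $c_y$; they do not depend on $j$. By Euler's identity, $\lambda\Psi(\xi/\lambda,\eta)=-\xi\cdot\nabla_\xi\Phi(y,\eta)$. With $\zeta_j(t):=\zeta(2^{j\delta}t)$, we obtain
\begin{multline*}
e^{-i\Phi(y,\xi)}b_0(2^{-j}\xi)\\
=2^{jk/2}\int e^{-i\xi\cdot\nabla_\xi\Phi(y,\eta)}c_y(2^{-j}\xi,\eta)\,\zeta_j(J_y(\eta))\,d\eta+E_{j,y}(2^{-j}\xi).
\end{multline*}
The error is supported in $\omega_0+B_2$, so $\|a(\xi)E_{j,y}(2^{-j}\xi)\|_\A\lesssim2^{-j\delta'}$. The errors thus sum to an operator bounded on $L^1$.

In the main term we separate the variables. Let $\chi_1$ be a bump function supported in $\omega_0+B_3$ and equal to $1$ on $\omega_0+B_2$. By \eqref{c-est} with $s=1$, we have the Fourier expansion
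$$c_y(\omega,\eta)=\chi_1(\omega)\sum_{\theta\in\mathbf Z^n}e^{i\theta\cdot\omega}c_{y,\theta}(\eta),\qquad|c_{y,\theta}(\eta)|\lesssim(1+|\theta|)^{-10n}|J_y(\eta)|^{1/4}.$$
Following \cite{tao}, we sum by parts, writing $\zeta_j=\sum_{0\le l\le j}(\zeta_l-\zeta_{l-1})$ with $\zeta_{-1}:=0$. The main terms then add up to
$$\sum_{\theta}\sum_{l\ge0}S_{\theta,l}A_{\theta,l}f.$$
Here $A_{\theta,l}f$ is the push-forward, under $(y,\eta)\mapsto\nabla_\xi\Phi(y,\eta)$, of the measure
$$c_{y,\theta}(\eta)\,(\zeta_l-\zeta_{l-1})(J_y(\eta))\,f(y)\,dy\,d\eta,$$
and $S_{\theta,l}$ is the Fourier multiplier operator with symbol
$$\sum_{l\le j\le j_1}2^{jk/2}a(\xi)\chi_1(2^{-j}\xi)e^{i\theta\cdot2^{-j}\xi}.$$

On the support of $(\zeta_l-\zeta_{l-1})(J_y)$ we have $|J_y|\lesssim2^{-l\delta}$. So $A_{\theta,l}f$ has total variation $O((1+|\theta|)^{-10n}2^{-l\delta/4}\|f\|_1)$.

The symbol of $S_{\theta,l}$ satisfies the Mikhlin conditions of order $n+1$ with constant $O((1+|\theta|)^{n+1})$, uniformly in $l$ and $j_1$. So $S_{\theta,l}$ is of weak-type $(1,1)$ with this constant \cite{stein}. Its kernel is a Schwartz function, so the bound extends to finite measures by mollification. Therefore
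$$\|S_{\theta,l}A_{\theta,l}f\|_{1,\infty}\lesssim(1+|\theta|)^{-8n}2^{-l\delta/4}\|f\|_1,$$
and \eqref{sum} completes the proof.

\section{Kernel bounds, and the remaining cases}\label{kernel-sec}

Let $1/2\le\rho\le1$ and $a\in S_\rho^{m_0}$. Let $K_j(x,y)$ be the kernel of $T_j$, and put
$$\Sigma_y:=\nabla_\xi\Phi(y,\omega_0+\overline{B_2}).$$
By Lemma \ref{cover}, the $t$-neighbourhood of $\Sigma_y$ has measure $O(t^{n-k})$ for $t\lesssim1$. The set $\Sigma_y$ is a Lipschitz function of $y\in Y$ in the Hausdorff distance.

\begin{proposition}\label{kernel}
For some $\delta'>0$, and all $y\in Y$ and $t>0$, we have
$$\int|K_j(x,y)|\,dx\lesssim1,\qquad\int_{\dist(x,\Sigma_y)\ge t}|K_j(x,y)|\,dx\lesssim(2^{j\rho}t)^{-1}+2^{-j\delta'}.$$
\end{proposition}

\begin{proof}
Put $\lambda=2^j$, $\phi=-\Phi(y,\cdot)$ and $b(\omega)=\Lambda\,a(y,\lambda\omega)b_0(\omega)$. Up to translation, $b$ satisfies \eqref{b-est}, and
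$$K_j(x,y)=\Lambda^{-1}\lambda^n(e^{i\lambda\phi}b)^\vee(\lambda x).$$
Suppose that $\rho>1/2$. The inverse Fourier transform of $\RR b$ is a superposition of the functions $\check c_b(\cdot,\eta)$, translated to points of $\lambda\Sigma_y$. Since $\lambda s=2^{j\rho}$, both claims follow from \eqref{c-kernel} and Proposition \ref{key}.

Suppose that $\rho=1/2$, so that $s=\lambda^{-1/2}$. Cover $\Sigma_y$ by $O(s^{-k})$ balls of radius $s$ with centres $x_q\in\Sigma_y$. Partition $b$ smoothly into pieces supported in boundedly overlapping balls of radius $s$. Assign each piece to an index $q$ for which $\nabla\phi=-x_q+O(s)$ on its support, and let $b_q$ be the sum of the pieces assigned to $q$. Then $g_q:=e^{i\lambda(\phi+x_q\cdot\omega)}b_q$ satisfies $|\partial^\alpha g_q|\lesssim s^{-|\alpha|}$. By \eqref{bern} and Cauchy--Schwarz,
$$\sum_q\int(1+s|x|)|\check g_q(x)|\,dx\lesssim s^{-n/2}\sum_q|\supp b_q|^{1/2}\lesssim s^{-(n+k)/2}=\Lambda.$$
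Both claims follow.
\end{proof}

We also need an $L^2$ estimate. The operator $T_j(1-2^{-2j}\Delta)^n$ has the form \eqref{normal}, with a symbol which is $2^{jm_0}$ times a bounded element of $S^0_\rho$. Hence
\begin{equation}\label{l2}
\|T_jf\|_2\lesssim2^{jm_0}\|(1-2^{-2j}\Delta)^{-n}f\|_2\le2^{jm_0}\|f\|_2.
\end{equation}
The kernel of $(1-2^{-2j}\Delta)^{-2n}$ is $O(2^{jn}(1+2^j|y|)^{-2n})$, and $2m_0+n=\rho(n-k)$. So if $\int_q|f|\le M$ for every dyadic cube $q$ of side $2^{-j}$, then
\begin{equation}\label{l2-mass}
\|T_jf\|_2^2\lesssim2^{j\rho(n-k)}M\|f\|_1.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main} for $\rho<1$]
We follow C.~Fefferman's idea \cite{f} of estimating part of the bad function in $L^2$, with a stopping rule adapted to the dimension of $\Sigma_y$. Fix a level $\alpha$. Since we estimate $Tf$ on a compact set, we may assume that $\alpha\ge\|f\|_1$.

Select the maximal dyadic cubes $Q$ with $\int_Q|f|>\alpha\,\ell(Q)^{n-k}$, where $\ell(Q)$ is the side length. They satisfy
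$$\ell(Q)<1,\qquad\sum_Q\ell(Q)^{n-k}\le\|f\|_1/\alpha,\qquad\int_Q|f|\lesssim\alpha\,\ell(Q)^{n-k}.$$
Let $f_i$ be the restriction of $f$ to the selected cubes of side $2^{-i}$, and let $g:=f-\sum_if_i$. Then
$$Tf=\sum_jT_j\Bigl(g+\sum_{i\ge j}f_i\Bigr)+\sum_jT_j\sum_{j\rho<i<j}f_i+\sum_j\sum_{i\le j\rho}T_jf_i=:G_1+G_2+G_3.$$

Pick $y_Q\in Q\cap Y$, and let $X$ be the union of the $C\ell(Q)$-neighbourhoods of the sets $\Sigma_{y_Q}$. Then $|X|\lesssim\|f\|_1/\alpha$. If $C$ is large, $x\notin X$ and $y\in Q\cap Y$, then $\dist(x,\Sigma_y)\ge\ell(Q)$. So Proposition \ref{kernel} gives
$$\|G_3\|_{L^1(\R^n\setminus X)}\lesssim\sum_i\sum_{j\ge i/\rho}(2^{i-j\rho}+2^{-j\delta'})\|f_i\|_1\lesssim\|f\|_1.$$

The outputs of the $T_j$ have boundedly overlapping Fourier supports, so they are almost orthogonal. Let $q$ be a dyadic cube of side $2^{-j}$. If $q$ is strictly contained in a selected cube, then $g+\sum_{i\ge j}f_i$ vanishes on $q$. Otherwise the parent of $q$ fails the selection inequality, and $\int_q|f|\lesssim\alpha2^{-j(n-k)}$. By \eqref{l2-mass}, and since $\rho<1$,
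$$\|G_1\|_2^2\lesssim\sum_j2^{-j(1-\rho)(n-k)}\alpha\|f\|_1\lesssim\alpha\|f\|_1.$$
For $i<j$ we have $\int_q|f_i|\lesssim\alpha2^{-i(n-k)}$. Hence $\|T_jf_i\|_2^2\lesssim2^{(j\rho-i)(n-k)}\alpha\|f_i\|_1$. By Cauchy--Schwarz in $i$,
$$\|G_2\|_2^2\lesssim\sum_j\sum_{i>j\rho}2^{(j\rho-i)(n-k)/2}\alpha\|f_i\|_1\lesssim\alpha\|f\|_1.$$
Chebyshev's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hardy}]
With Proposition \ref{kernel} in hand, we can argue essentially as in \cite{sss}. Since $T$ is bounded on $L^2$, it suffices to bound $Tf$ in $L^1$ for an atom $f$. Thus $f$ has mean zero, is supported in a ball of radius $t$, and satisfies $|f|\le t^{-n}$. (We do not restrict $f$ to $Y$ here.) If $t\ge1$ the $L^2$ bound suffices, so let $t<1$. We may assume that the ball contains a point $y_0\in Y$.

The function $2^{-j}\nabla_yK_j$ is a kernel of the same kind as $K_j$. So Proposition \ref{kernel} and the cancellation of $f$ give $\|T_jf\|_1\lesssim2^jt$. This is summable over $2^jt\le1$.

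For $2^jt>1$, let $X_j$ be the neighbourhood of $\Sigma_{y_0}$ of radius
$$R:=Ct+2^{-j\rho}(2^jt)^{1/2}\lesssim1.$$
Proposition \ref{kernel} bounds the $L^1$ norm of $T_jf$ off $X_j$ by $O((2^jt)^{-1/2}+2^{-j\delta'})$. On $X_j$, Cauchy--Schwarz and \eqref{l2} give the bound
$$R^{(n-k)/2}2^{jm_0}t^{-n/2}\lesssim(2^jt)^{-k/2}+(2^jt)^{-n/4}.$$
Both bounds are summable over $2^jt>1$. So $T$ maps $H^1$ to $L^1$.

Now apply Fefferman--Stein interpolation \cite{fs} to the operators with symbols $a(y,\xi)(1+|\xi|^2)^{z/2}$, using the $L^2$ bound at order $0$. This gives the $L^p$ bounds for $1<p\le2$. By Section \ref{notation-sec}, they hold both for \eqref{T-def} and for its adjoint. The case $p>2$ follows by duality.
\end{proof}

\section{Symbols adapted to the phase}\label{adapted-sec}

We now prove Theorem \ref{adapted}. We may assume that $\eps\le1$. Put
$$\mathcal V(x,\xi):=\det\bigl(I+|\xi|^4(\nabla_\xi^2\Phi)^2\bigr)^{1/2},\qquad a_\lambda(x,\omega):=a(x,\lambda\omega).$$
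For $|\omega|\sim1$ we have $\mathcal V(x,\lambda\omega)\sim\W_{\lambda\Phi(x,\cdot)}(\omega)\lesssim\lambda^{n-1}$.

The first step is to improve the pointwise hypothesis. Let $B$ be a ball of radius $r=\lambda^{-\delta_1}$ in the $(x,\omega)$ variables, meeting $\supp a_\lambda$ at a point with $|\omega|\sim1$. Let $M$ be a minor of $\lambda\nabla_\omega^2\Phi$. By hypothesis, $|a_\lambda|^2|M|\lesssim\lambda^{-2\eps}$ on $B$. Replace $a_\lambda$, $M$, and any fixed derivative of $a_\lambda$ by Taylor polynomials, of a degree so large that the errors on $B$ are $O(\lambda^{-10n})$. For polynomials of bounded degree on $B$, the supremum of a product is comparable to the product of the suprema, and each derivative costs $O(r^{-1})$. Hence
\begin{equation}\label{upgrade}
\sup_B|\partial^\beta a_\lambda|\cdot\sup_B\mathcal V(x,\lambda\omega)^{1/2}\lesssim_{\beta,\delta_1}r^{-|\beta|}\lambda^{-\eps}.
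\end{equation}

Fix $x$, apply Proposition \ref{wiener} with $\rho=1$ on each of $O(r^{-n})$ balls in $\omega$, and take $\delta_1$ small. By \eqref{upgrade}, the part of $e^{i\Phi(x,\cdot)}a(x,\cdot)$ at frequency $\lambda$ has Wiener norm $O(\lambda^{-\eps/2})$. Summing over dyadic $\lambda$ shows that the kernel of $T$ is integrable in $y$, uniformly in $x$. So $T$ is bounded on $L^\infty$. The same computation shows that an operator \eqref{normal} is bounded on $L^1$ whenever its symbol satisfies the hypothesis of the theorem.

It remains to check that the hypothesis survives the passage from \eqref{T-def} to \eqref{normal}. Taking $\delta_1$ small in \eqref{upgrade} gives
$$|\xi|^{|\beta|}|\partial_x^\alpha\partial_\xi^\beta a|\lesssim_{\alpha,\beta}|\xi|^{-\eps/2}\mathcal V^{-1/2}.$$
By the stationary phase expansion, the new symbol is bounded by finitely many such terms, evaluated at the corresponding point of the canonical relation, plus $O(|\xi|^{-n})$.

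Finally, the weights $\mathcal V$ for the two phases are comparable at corresponding points. Indeed, consider the differential of the projection of the canonical relation to $(x,y)$, at a point with $|\xi|\sim1$. In either parametrization it equals $\operatorname{diag}(I,\nabla_\xi^2\Phi)$, up to bounded factors with bounded inverses. So the singular values of the two Hessians are comparable. The new symbol therefore satisfies the hypothesis with $\eps/2$ in place of $\eps$, and $T$ is bounded on $L^1$.

\section{Remarks}

The argument of Section \ref{factor-sec} did not use the condition $\det\nabla_y\nabla_\xi\Phi\neq0$, nor any regularity of $\Phi$ in $y$ beyond measurability. So for $\rho=1$, the partial sums of \eqref{normal} are uniformly of weak-type $(1,1)$ as soon as the phases $\Phi(y,\cdot)$ are uniformly smooth and have Hessians of rank at most $k$.

Our proofs give no information on the set where the leaves fail to extend continuously. In particular they say nothing about the geometric conjecture in \cite{r4}.

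We have treated only real phases. We have also not addressed the other suggestion made in \cite{tao}, of allowing less regular symbols while keeping the order $-(n-1)/2$. For symbols which are rough in the angular variables only, the separation of variables in Section \ref{factor-sec} is no longer available, and we do not know whether the weak-type bound holds.

\end{document}
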